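\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\Frob{\mathrm{Frob}}
\def\Ind{\mathrm{Ind}}
\def\Gal{\mathrm{Gal}}
\def\res{\mathrm{res}}

\begin{document}

\title{On the mod-$p$ cohomology of $GL_n$ over radical extensions of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $L$ be a number field obtained from a totally real or CM field by successively adjoining $p$-th roots. We show that every system of Hecke eigenvalues in the mod-$p$ cohomology of congruence subgroups of $GL_n(L)$ comes from an $n$-dimensional Galois representation. This proves Ash's conjecture, for all $n$, over many fields which are neither totally real nor CM. Examples are the fields $\Q(\sqrt[p]{a})$ for odd $p$ and, for $p=2$, all quadratic extensions of totally real or CM fields. The proof locates the cohomology of $GL_n$ over $L$ in the Borel cohomology of a $p$-singular locus attached to a general linear group over a subfield.
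\end{abstract}

\maketitle

\section{Introduction}

This paper is motivated by a conjecture which predicts that Hecke eigenclasses in the mod-$p$ cohomology of arithmetic groups are governed by Galois representations. It was formulated over $\Q$ by Ash \cite{A1}. Over arbitrary number fields it is part of the conjectures of Calegari and Geraghty \cite{CG}.

To state it, fix a prime $p$, put $k=\overline{\F}_p$, and let $F$ be a number field with absolute Galois group $G_F$. A finite set $S$ of rational primes is \emph{admissible} for $F$ if it contains $p$ and the primes which ramify in $F$. We write $v\notin S$ if $v$ is a finite place which does not lie above $S$, and $q_v$ for the order of its residue field $\F_v$. For such $v$ the Hecke operators $T_{v,1},\ldots,T_{v,n}$ act on the cohomology with coefficients in $k$ of $GL_n$ over $F$, at any level supported in $S$. A system $\theta$ of simultaneous eigenvalues will be called an \emph{eigensystem of type} $(n,F,S)$ (cf. section \ref{hecke}). With $T_{v,0}=1$, its Hecke polynomials are
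$$
P_v(\theta;X)=\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}\,\theta(T_{v,i})X^i\ .
$$
The conjecture says that for every admissible $S$ and every such $\theta$ there is a continuous semisimple representation $\rho_\theta:G_F\to GL_n(k)$, unramified outside $S$, with
\begin{equation}\label{attached}
\det\big(1-X\rho_\theta(\Frob_v)\big)=P_v(\theta;X)\quad\text{for all } v\notin S\ .
\end{equation}
We refer to this statement as $A(n,F,p)$.

For $n=1$ it follows from class field theory. Scholze \cite{S} proved it for all $n$ and $p$ if $F$ is totally real or CM, after Harris, Lan, Taylor and Thorne \cite{HLTT} had treated classes of characteristic zero. These proofs relate $GL_n$ over $F$ to the boundary of a Shimura variety, and for other fields no such variety is available. We know of no earlier case of $A(n,F,p)$ in which $n\geq 2$ and $F$ is neither totally real nor CM.

Our strategy comes from Henn's work \cite{H1,H2}. There the mod-$2$ cohomology of $SL_3(\Z[\frac12,i])$ is determined in high degrees by passing to the singular locus, which is controlled by the centralizers of elementary abelian subgroups. We read this relation in the other direction: for us the centralizer is the unknown group, and the information comes from the ambient group. Suppose that $L=K(g)$ has degree $d$ over $K$ and that $g^p\in K^\times$. Conjugation by $g$ is then an automorphism of $GL_{dn}(K)$ whose $p$-th power is trivial and whose fixed group is $GL_n(L)$, even though $g$ itself usually has infinite order.

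In a first step we use the singular locus of this automorphism to move eigensystems from $L$ to $K$. If the conjecture holds over $K$, this gives a representation of $G_K$ which ought to be induced from $\rho_\theta$. In a second step we recover $\rho_\theta$ from such representations by letting $\theta$ vary through its twists.

Our main results are the following. For a place $w$ of $L$ above $v$ we write $f_w=[\F_w:\F_v]$.

\begin{thm}\label{induction}
Let $L=K(g)$ be an extension of number fields of degree $d$ with $g^p\in K^\times$, and let $S$ be admissible for $L$. For every eigensystem $\theta$ of type $(n,L,S)$ there is an eigensystem $\Theta$ of type $(dn,K,S)$ such that
$$
P_v(\Theta;X)=\prod_{w|v}P_w(\theta;X^{f_w})\quad\text{for all } v\notin S\ .
$$
\end{thm}

We call $L$ a \emph{$p$-radical extension} of $K$ if there are fields $K=L_0\subset\ldots\subset L_r=L$ with $L_{j+1}=L_j(g_j)$ and $g_j^p\in L_j^\times$.

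\begin{thm}\label{main}
a) For $L/K$ as in Theorem \ref{induction}, $A(dn,K,p)$ implies $A(n,L,p)$.

b) If $L$ is a $p$-radical extension of a totally real or CM field, then $A(n,L,p)$ holds for all $n$.

c) If in addition $p$ is odd, then the representations $\rho_\theta$ in (b) are odd. That is, for every complex conjugation $c\in G_L$ the multiplicities of $1$ and $-1$ as eigenvalues of $\rho_\theta(c)$ differ by at most one.
\end{thm}

\begin{rem}\label{credit}
The use of Smith theory to transport Hecke eigenvalues mod $p$ is not new. Ash \cite{A2} used it to construct eigenclasses for congruence subgroups of $GL_n(\Z)$, and Treumann and Venkatesh \cite{TV} developed it for general automorphisms of order $p$. The mechanism behind Theorem \ref{induction} is theirs, and the map $\beta$ of section \ref{heckeops} is an instance of their Brauer homomorphism. We give a direct proof in the case we need. The idea of separating the constituents of a Galois representation by twisting is borrowed from \cite{HLTT} and \cite{S}. What we add is the application of these tools to radical extensions, the descent argument of section \ref{descent}, and the resulting Theorem \ref{main}.
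\end{rem}

The next result is immediate from Theorem \ref{main} and, for (c), Kummer theory.

\begin{cor}
$A(n,L,p)$ holds for all $n$ in each of the following cases.

a) $L=\Q(\alpha)$ with $\alpha^{p^r}\in\Q^\times$ for some $r$.

b) $p=2$ and $L$ is obtained from a totally real or CM field by a sequence of quadratic extensions.

c) $L$ is a Galois extension of $p$-power degree of a CM field which contains a primitive $p$-th root of unity. \qed
\end{cor}

For example, every mod-$3$ eigenclass for $GL_2$ over the complex cubic field $\Q(\sqrt[3]{2})$ has a Galois representation. We do not prove the conjecture for all number fields, nor do we construct $p$-adic representations.

Section \ref{prelim} collects what we need about singular loci and Hecke operators. Theorem \ref{induction} is proved in section \ref{radical} and Theorem \ref{main} in section \ref{descent}. In section \ref{general} we draw a consequence for automorphic representations and explain the limits of the method.

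\section{The singular locus and Hecke eigensystems}\label{prelim}

\subsection{The singular locus}
For a $\Gamma$-space $Y$ we write $H^*_\Gamma(Y)$ for the cohomology of the Borel construction with coefficients in $k$. For a set $\cL$ let $C(\cL)$ be the space of all functions $\cL\to k$. If $D$ is a contractible $\Gamma$-space and $\cL$ is a $\Gamma$-set, there is a natural isomorphism
\begin{equation}\label{borel}
H^*_\Gamma(D\times\cL)\cong H^*(\Gamma;C(\cL))\ .
\end{equation}

We only need the centralizer decomposition of \cite{H1} in $p$-rank one, where it goes back to Brown (\cite{B}, Chapter X). Our spaces are not acyclic, so we include the short argument.

\begin{prop}\label{singular}
Let a discrete group $\Gamma$ act smoothly and properly on a manifold $Y$, and assume that all isotropy groups have order $1$ or $p$. Then for $m>\dim Y$ restriction gives an isomorphism
$$
H^m_\Gamma(Y)\cong\prod_{E}H^m_{N_\Gamma(E)}(Y^E)\ ,
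$$
where $E$ runs through the conjugacy classes of subgroups of order $p$. In particular $H^m_\Gamma(Y)=0$ for $m>\dim Y$ if the action is free.
\end{prop}

\begin{proof}
Give $Y$ an equivariant triangulation \cite{I}. The singular locus $Y_s$, which consists of the points with non-trivial isotropy group, is the disjoint union of the subcomplexes $Y^E$ for all subgroups $E$ of order $p$. Hence $H^m_\Gamma(Y_s)$ is the displayed product. The cells outside $Y_s$ are permuted freely, so $H^m_\Gamma(Y,Y_s)=H^m(\Gamma\backslash Y,\Gamma\backslash Y_s;k)$. This vanishes for $m>\dim Y$.
\end{proof}

\subsection{Hecke eigensystems}\label{hecke}
Let $\A_F$ be the ring of finite adeles of $F$. An \emph{$S$-level} is a compact open subgroup of $GL_n(\A_F)$ of the form $U=U_S\times\prod_{v\notin S}GL_n(\cO_v)$. We put
$$
\cL_U=GL_n(\A_F)/U\ ,\qquad H^*(U)=H^*(GL_n(F);C(\cL_U))\ .
$$
By Shapiro's lemma $H^*(U)$ is the direct sum of the cohomologies of finitely many congruence subgroups of $GL_n(F)$. It is finite dimensional in each degree \cite{BS}. If these subgroups are torsion free, then by (\ref{borel}) it is the cohomology of the usual locally symmetric space of level $U$.

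A point $x\in\cL_U$ determines a lattice $x_v\subset F_v^n$ for each $v\notin S$. We call $y$ a \emph{$(v,i)$-neighbour} of $x$ if $y$ agrees with $x$ away from $v$, $y_v\subset x_v$ and $x_v/y_v\cong\F_v^i$. The Hecke operator $T_{v,i}$ is given on $C(\cL_U)$ by
$$
(T_{v,i}\phi)(x)=\sum_y\phi(y)\ ,
$$
where $y$ runs through the $(v,i)$-neighbours of $x$. These operators commute with each other and with $GL_n(F)$. So $H^*(U)$ is a module over the polynomial algebra $\T(n,F,S)$ over $k$ on the symbols $T_{v,i}$, for $v\notin S$ and $1\leq i\leq n$.

A homomorphism $\theta:\T(n,F,S)\to k$ \emph{occurs} in a finite dimensional module if it has an eigenvector there. Equivalently, the localization of the module at $\ker\theta$ is non-zero. Since localization is exact, a homomorphism which occurs in a subquotient occurs in the module. Likewise, one which occurs in the abutment of a first quadrant spectral sequence of finite dimensional modules occurs in the $E_2$-term. An \emph{eigensystem of type} $(n,F,S)$ is a homomorphism which occurs in $H^j(U)$ for some $j$ and some $S$-level $U$. The polynomials $P_v(\theta;X)$ have degree $n$, because $T_{v,n}$ acts invertibly.

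If all prime factors of the integer $M$ lie in $S$, we denote by $U(M)$ the principal congruence subgroup of level $M$ in $GL_n(\widehat{\cO}_F)$. For a continuous character $\chi:G_F\to k^\times$ we let $S_\chi$ be the union of $S$ with the rational primes above which $\chi$ ramifies. We write $\chi(v)=\chi(\Frob_v)$ for $v\notin S_\chi$.

\begin{lem}\label{twist}
Let $\theta$ be an eigensystem of type $(n,F,S)$.

a) $\theta$ occurs in $H^*(U(M))$ for all sufficiently divisible $M$ with prime factors in $S$.

b) If $\chi$ has odd order, there is an eigensystem $\theta_\chi$ of type $(n,F,S_\chi)$ with $P_v(\theta_\chi;X)=P_v(\theta;\chi(v)X)$ for all $v\notin S_\chi$.
\end{lem}

\begin{proof}
a) Let $\theta$ occur in $H^*(U)$. Right translation identifies the Hecke modules of conjugate levels, so we may assume $U\subset GL_n(\widehat{\cO}_F)$. For sufficiently divisible $M$ the group $U(M)$ is a normal subgroup of $U$. The quotient acts freely on $\cL_{U(M)}$ with orbit set $\cL_U$, and this gives a spectral sequence of Hecke modules
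\begin{equation}\label{HS}
H^s\big(U/U(M);H^t(U(M))\big)\Longrightarrow H^{s+t}(U)\ .
\end{equation}
Hence $\theta$ occurs in some $H^t(U(M))$.

b) As $\chi$ has odd order, class field theory turns it into a character of $\A_F^\times/F^\times$ which sends a uniformizer at $v\notin S_\chi$ to $\chi(v)$. Apply (a) to the restriction of $\theta$ to $\T(n,F,S_\chi)$, choosing $M$ such that $\chi\circ\det$ is trivial on $U(M)$. Multiplication by $\chi\circ\det$ is a $GL_n(F)$-equivariant automorphism $\mu$ of $C(\cL_{U(M)})$, and $T_{v,i}\,\mu=\chi(v)^i\mu\,T_{v,i}$. So $\mu$ takes an eigenvector for $\theta$ to an eigenvector with the required eigenvalues.
\end{proof}

The arithmetic input for Theorem \ref{main} is the following.

\begin{thm}\label{scholze}
a) {\rm(\cite{S}, Corollary V.4.3)} If $K$ is totally real or CM, then $A(n,K,p)$ holds for all $n$ and $p$.

b) {\rm(\cite{CL})} If $K$ is totally real and $p$ is odd, then the resulting representations are odd.
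\end{thm}

\begin{rem}
These results are stated for sufficiently small levels, which is no restriction by Lemma \ref{twist}. The normalizations of (\ref{attached}) in the literature differ by duals and cyclotomic twists, and these affect neither existence nor oddness. For general $K$ Theorem \ref{scholze} rests on the endoscopic classification of Arthur and Mok, and parts (b) and (c) of Theorem \ref{main} inherit this dependence. If $K$ is a CM field containing an imaginary quadratic field, Theorem \ref{scholze}(a) is independent of that classification (\cite{S}, section V.4).
\end{rem}

\section{The singular locus for a radical extension}\label{radical}

In this section $L=K(g)$ has degree $d$ over $K$, $a=g^p\in K^\times$, and $S$ is admissible for $L$. We may assume $d>1$.

\subsection{The groups}
We regard $V=L^n$ as a $K$-vector space of dimension $dn$. Let $G$ be the group of its $K$-linear automorphisms and $H$ the subgroup of $L$-linear ones, both viewed as algebraic groups over $K$. Thus $H(K)=GL_n(L)$ and $H(\A_K)=GL_n(\A_L)$. Let $\sigma$ be conjugation by $g$. Because $g^p$ is central, $\sigma$ is an automorphism of $G$ of order $p$. Because $g$ generates $L$, its fixed group is $H$.

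For a finite place $v$ of $K$ put $\cO_{L,v}=\cO_L\otimes_{\cO_K}\cO_v$.

\begin{lem}\label{good}
For $v\notin S$ there is a multiple $g_v\in K_v^\times g$ which is a unit of $\cO_{L,v}$ and satisfies $\cO_v[g_v]=\cO_{L,v}$.
\end{lem}

\begin{proof}
The place $v$ is unramified in $L$. For all $w|v$ the normalized valuation of $g$ at $w$ is therefore the same integer $v(a)/p$. Dividing $g$ by this power of a uniformizer of $K_v$ gives a unit $g_v$ with $g_v^p\in\cO_v^\times$. As $v\nmid p$, the polynomial $X^p-g_v^p$ is separable modulo $v$. So is its factor, the minimal polynomial of $g_v$ over $K_v$. Hence $\cO_v[g_v]$ is an \'etale order in $L\otimes_KK_v$, and thus the maximal order.
\end{proof}

Fix an integer $M$ which is divisible by $p^2$ and has all its prime factors in $S$. Let $U_0\subset G(\A_K)$ be the group of automorphisms of $\widehat{\cO}_L^{\,n}$ which are congruent to $1$ modulo $M$, and put
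$$
U=\bigcap_{j=0}^{p-1}\sigma^j(U_0)\ .
$$
This is a $\sigma$-stable compact open subgroup. By Lemma \ref{good} its component at $v\notin S$ is the full stabilizer of the lattice $\cO_{L,v}^n$. After a choice of basis of $V$ it is therefore conjugate to an $S$-level for $GL_{dn}$ over $K$. We use the notation of section \ref{hecke} for it. Since $\sigma$ fixes $H$ pointwise,
$$
U':=U\cap H(\A_K)=U_0\cap H(\A_K)
$$
is the principal congruence subgroup of level $M$ in $GL_n(\widehat{\cO}_L)$. Put
$$
\cL=G(\A_K)/U\ ,\quad \cL'=H(\A_K)/U'\ ,\quad \Gamma=G(K)\rtimes\langle\sigma\rangle\ ,\quad \Delta=H(K)\times\langle\sigma\rangle\ .
$$
The group $\Gamma$ acts on $\cL$, with $\sigma(xU)=\sigma(x)U$, and $\cL'$ is a $\Delta$-stable subset of the fixed point set $\cL^\sigma$. At a place $v\notin S$ we have $\sigma(x)U_v=g_vxU_v$, so $\sigma$ acts on lattices by $x_v\mapsto g_vx_v$. In particular it preserves the neighbour relations, and $\T(dn,K,S)$ acts on the $\Gamma$-module $C(\cL)$.

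\subsection{The centralizer and its cohomology}
Let $D$ be the product, over the infinite places $v$ of $K$, of the cones of positive definite symmetric or hermitian forms on $V\otimes_KK_v$. The group $G(K\otimes\R)$ acts linearly on the convex set $D$. We let $\sigma$ act as the element $(|a|_v^{-1/p}g)_v$, where $|\ |_v$ is the ordinary absolute value. The $p$-th power of this element consists of scalars of absolute value one, and these act trivially. We obtain an action of $\Gamma$ on $D$. The fixed point set $D^\sigma$ is convex, and it is non-empty by averaging. So both $D$ and $D^\sigma$ are contractible.

The group $G(K)$ acts properly on $Y=D\times\cL$, and hence so does $\Gamma$. The isotropy groups in $G(K)$ are finite and embed into conjugates of the component of $U_0$ at $p$. That component is torsion free because $p^2|M$. Thus $G(K)$ acts freely on $Y$, and the isotropy groups in $\Gamma$ have order $1$ or $p$.

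Restriction of groups and of functions defines a map
$$
r:H^m(\Gamma;C(\cL))\to H^m(\Delta;C(\cL'))\ .
$$

\begin{prop}\label{onto}
The map $r$ is surjective for $m>\dim D$.
\end{prop}

\begin{proof}
The subgroup $\langle\sigma\rangle$ maps isomorphically onto the abelian group $\Gamma/G(K)$. Its normalizer in $\Gamma$ is therefore its centralizer, which is $\Delta$. By Proposition \ref{singular} the restriction
$$
H^m_\Gamma(D\times\cL)\to H^m_\Delta(D^\sigma\times\cL^\sigma)
$$
is surjective. The further restriction to $H^m_\Delta(D^\sigma\times\cL')$ is split surjective, because $D^\sigma\times\cL'$ is a $\Delta$-stable union of components. Under (\ref{borel}) the composite is $r$.
\end{proof}

Since $\sigma$ acts trivially on $\cL'$, the K\"unneth formula gives an isomorphism of $\T(n,L,S)$-modules
\begin{equation}\label{kunneth}
H^m(\Delta;C(\cL'))\cong\bigoplus_{j=0}^mH^j(U')\otimes_kH^{m-j}(\Z/p;k)\cong\bigoplus_{j=0}^mH^j(U')\ .
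\end{equation}

\subsection{The Hecke operators}\label{heckeops}
We define a homomorphism of $k$-algebras
$$
\beta:\T(dn,K,S)\to\T(n,L,S)\ ,\qquad \beta(T_{v,i})=\sum_{(i_w)}\ \prod_{w|v}T_{w,i_w}\ ,
$$
where the sum is over all families $(i_w)_{w|v}$ with $0\leq i_w\leq n$ and $\sum f_wi_w=i$.

\begin{prop}\label{equivariant}
For $m>\dim D$ we have $r\circ T=\beta(T)\circ r$ for all $T\in\T(dn,K,S)$.
\end{prop}

\begin{proof}
It suffices to treat $T=T_{v,i}$. Let $x\in\cL'$ and let $y\in\cL$ be a $(v,i)$-neighbour of $x$. By Lemma \ref{good}, $y$ is fixed by $\sigma$ if and only if $y_v$ is an $\cO_{L,v}$-lattice. In that case $y\in\cL'$, and since $v$ is unramified in $L$ we have $x_v/y_v\cong\bigoplus_{w|v}\F_w^{i_w}$ with $\sum f_wi_w=i$. Conversely, every $\cO_{L,v}$-sublattice of $x_v$ with such a quotient gives a fixed neighbour. So the fixed neighbours of $x$ are exactly the points over which $\beta(T_{v,i})$ sums.

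Let $\Omega$ be the $\Delta$-set of pairs $(x,y)$ in which $x\in\cL'$ and $y$ is a $(v,i)$-neighbour of $x$ not fixed by $\sigma$. We get an equation of $\Delta$-maps from $C(\cL)$ to $C(\cL')$,
$$
\res\circ T_{v,i}=\beta(T_{v,i})\circ\res+\pi_{1*}\pi_2^*\ .
$$
Here $\pi_2^*:C(\cL)\to C(\Omega)$ is pull-back along the second projection, and $\pi_{1*}:C(\Omega)\to C(\cL')$ is summation over the finite fibres of the first. Therefore $r\circ T_{v,i}-\beta(T_{v,i})\circ r$ factors through
$$
H^m(\Delta;C(\Omega))\cong H^m_\Delta(D^\sigma\times\Omega)\ .
$$
The action of $\Delta$ on $D^\sigma\times\Omega$ is proper, and it is free. Indeed, suppose that $h\sigma^j$ with $h\in H(K)$ fixes $(\delta,x,y)$. Then $h$ fixes the point $(\delta,x)$ of $Y$, so $h=1$. Now $\sigma^jy=y$ forces $\sigma^j=1$. Hence this cohomology group vanishes by Proposition \ref{singular}.
\end{proof}

\begin{lem}\label{polynomial}
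For every homomorphism $\theta:\T(n,L,S)\to k$ and every $v\notin S$,
$$
P_v(\theta\circ\beta;X)=\prod_{w|v}P_w(\theta;X^{f_w})\ .
$$
\end{lem}

\begin{proof}
Put $\varepsilon(q,i)=(-1)^iq^{i(i-1)/2}$. After expanding both sides it remains to show that
\begin{equation}\label{moebius}
\varepsilon(q_v,i)\equiv\prod_{w|v}\varepsilon(q_w,i_w)\pmod p\qquad\text{if } i=\sum f_wi_w\ .
\end{equation}
The M\"obius number of a finite poset with least element $\hat0$ and greatest element $\hat1$ is $\sum_t(-1)^tc_t$, where $c_t$ counts the chains $\hat0=z_0<\ldots<z_t=\hat1$. It is multiplicative on products, and for the poset of subspaces of $\F_q^i$ it equals $\varepsilon(q,i)$ (\cite{St}, sections 3.8 and 3.10).

Consider the poset of $\F_v$-subspaces of $\bigoplus_{w|v}\F_w^{i_w}$. Its M\"obius number is the left side of (\ref{moebius}). The element $g_v$ acts on it, and $g_v^p$ acts trivially. By Lemma \ref{good} the fixed subposet consists of the $\cO_{L,v}$-submodules. It is thus the product of the posets of $\F_w$-subspaces of the $\F_w^{i_w}$, and its M\"obius number is the right side of (\ref{moebius}). The chains which do not lie in the fixed subposet fall into orbits of size $p$, and the congruence follows.
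\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}]
By Lemma \ref{twist} we can choose $M$ such that $\theta$ occurs in some $H^j(U')$. Put $\Theta=\theta\circ\beta$ and choose $m>\max(j,\dim D)$. By (\ref{kunneth}), $\Theta$ occurs in $H^m(\Delta;C(\cL'))$, regarded as a module over $\T(dn,K,S)$ via $\beta$. By Propositions \ref{onto} and \ref{equivariant} this module is a quotient of $H^m(\Gamma;C(\cL))$.

The spectral sequence of the normal subgroup $G(K)$ of $\Gamma$,
$$
H^s\big(\langle\sigma\rangle;H^t(U)\big)\Longrightarrow H^{s+t}(\Gamma;C(\cL))\ ,
$$
consists of finite dimensional Hecke modules. Hence $\Theta$ occurs in its $E_2$-term, whose entries are subquotients of the $H^t(U)$. So $\Theta$ is an eigensystem of type $(dn,K,S)$. Its Hecke polynomials are given by Lemma \ref{polynomial}.
\end{proof}

\section{Step 2: descent of the Galois representation}\label{descent}

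Here $L/K$ may be any extension of number fields, say of degree $d$, and $S$ is admissible for $L$. Representations are continuous for the discrete topology on $k$, so they have finite image. Recall that for a representation $W$ of $G_L$, and a place $v$ above which $L$ and $W$ are unramified,
\begin{equation}\label{artin}
\det\big(1-X\,\Frob_v\mid\Ind_{G_L}^{G_K}W\big)=\prod_{w|v}\det\big(1-X^{f_w}\Frob_w\mid W\big)\ .
\end{equation}

\begin{prop}\label{extract}
For each place $w\notin S$ of $L$ let $P_w(X)\in k[X]$ be a polynomial of degree $n$ with constant term $1$. Assume that for every character $\chi:G_L\to k^\times$ of odd order there is a semisimple representation $R_\chi:G_K\to GL_{dn}(k)$, unramified outside $S_\chi$, with
\begin{equation}\label{hyp}
\det\big(1-XR_\chi(\Frob_v)\big)=\prod_{w|v}P_w\big(\chi(w)X^{f_w}\big)\quad\text{for all } v\notin S_\chi\ .
\end{equation}
Then there is a semisimple representation $\rho:G_L\to GL_n(k)$, unramified outside $S$, such that $\det(1-X\rho(\Frob_w))=P_w(X)$ for all $w\notin S$.
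\end{prop}

\begin{proof}
Let $K'$ be the compositum of the Galois closure of $L/K$ and the field cut out by $R_1$. It is a finite Galois extension of $K$ which is unramified outside $S$. Put $N=G_{K'}$. Fix an odd prime $\ell\neq p$ with $\ell>d$ and $\ell\nmid[K':K]$, and let $\mu_\ell\subset k^\times$ be the group of $\ell$-th roots of unity. As $f_w<\ell$, each element of $\mu_\ell$ has a unique $f_w$-th root in $\mu_\ell$.

We say that $\chi:G_L\to\mu_\ell$ \emph{separates} a place $v$ of $K$ if $v\notin S_\chi$ and the elements $\chi(w)^{1/f_w}\in\mu_\ell$, for $w|v$, are pairwise distinct. By the Grunwald--Wang theorem (\cite{AT}, Chapter X), characters with values in $\mu_\ell$ can be prescribed arbitrarily on the decomposition groups at finitely many places. Since $\ell>d$, any finite set of places $v\notin S$ is therefore separated by some $\chi$.

Enumerate the places $v\notin S$ of $K$ as $v_1,v_2,\ldots$, in such a way that $v_1$ splits completely in $K'$. In the first three steps below, $\chi$ is a character which separates $v_1$.

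1. For $\tau\in G_K/G_L$ define a character of $N$ by $\chi_\tau(\gamma)=\chi(\tau^{-1}\gamma\tau)$. We claim that
\begin{equation}\label{restriction}
R_\chi|_N\cong\bigoplus_{\tau\in G_K/G_L}\chi_\tau^{\oplus n}\ .
\end{equation}
Let $v\notin S_\chi$ split completely in $K'$. Then $R_1(\Frob_v)=1$, and (\ref{hyp}) for the trivial character gives $\prod_{w|v}P_w(X)=(1-X)^{dn}$. Hence $P_w(X)=(1-X)^n$ for every $w|v$. Now (\ref{hyp}) for $\chi$ and (\ref{artin}) show that $\Frob_v$ has the same characteristic polynomial on $R_\chi$ as on $(\Ind_{G_L}^{G_K}\chi)^{\oplus n}$.

By Chebotarev's theorem the same holds for every element of $N$. The restriction of $(\Ind_{G_L}^{G_K}\chi)^{\oplus n}$ to $N$ is the right side of (\ref{restriction}). The left side is semisimple by Clifford's theorem, because $N$ is normal in $G_K$. The claim follows from the Brauer--Nesbitt theorem.

2. On a Frobenius element at $v_1$ the characters $\chi_\tau$ take the $d$ values $\chi(w)$, for $w|v_1$, and these are distinct. So (\ref{restriction}) is the decomposition into isotypic components. The group $G_K$ permutes these components transitively, and the stabilizer of the component $W$ belonging to $\chi|_N$ is $G_L$. Therefore
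$$
R_\chi\cong\Ind_{G_L}^{G_K}W\ ,\qquad\dim W=n\ .
$$
Let $\rho_\chi$ be the semisimplification of $W\otimes\chi^{-1}$. It is trivial on $N$, so it is a representation of the finite group $\Gal(K'/L)$. In particular it is unramified outside $S$. Put $Q_w(X)=\det(1-X\rho_\chi(\Frob_w))$. Then (\ref{artin}) and (\ref{hyp}) give
\begin{equation}\label{products}
\prod_{w|v}P_w\big(\chi(w)X^{f_w}\big)=\prod_{w|v}Q_w\big(\chi(w)X^{f_w}\big)\quad\text{for all } v\notin S_\chi\ .
\end{equation}

3. We claim that $P_w=Q_w$ for all $w|v$ if $\chi$ separates $v$. The group $k^\times$ is the product of its $\ell$-primary part and its prime-to-$\ell$ part. The reciprocal roots of $P_w(X^{f_w})$ are eigenvalues of $R_1(\Frob_v)$, so their orders divide $[K':K]$. Those of $Q_w(X^{f_w})$ have orders dividing $f_w[K':L]$. All these orders are prime to $\ell$.

Replacing $X^{f_w}$ by $\chi(w)X^{f_w}$ multiplies the reciprocal roots by $\chi(w)^{1/f_w}\in\mu_\ell$. On either side of (\ref{products}), the factor belonging to $w$ therefore collects exactly those reciprocal roots whose $\ell$-primary component is $\chi(w)^{1/f_w}$. So the factors agree one by one, and the claim follows.

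4. For each $j$ choose a character $\chi^{(j)}$ which separates $v_1,\ldots,v_j$. Up to isomorphism the group $\Gal(K'/L)$ has only finitely many semisimple representations of dimension $n$. One of them, say $\rho$, is thus isomorphic to $\rho_{\chi^{(j)}}$ for infinitely many $j$. Given $v=v_i$, we apply step 3 with such a $j\geq i$. This shows that $\rho$ has the required polynomials at all $w|v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
a) Let $\theta$ be an eigensystem of type $(n,L,S)$ and let $\chi$ be a character of $G_L$ of odd order. Apply Theorem \ref{induction} to the eigensystem $\theta_\chi$ of Lemma \ref{twist}. We get an eigensystem of type $(dn,K,S_\chi)$ with Hecke polynomials $\prod_{w|v}P_w(\theta;\chi(w)X^{f_w})$. The set $S_\chi$ is admissible for $K$, so $A(dn,K,p)$ provides a representation $R_\chi$ which satisfies (\ref{hyp}) with $P_w(X)=P_w(\theta;X)$. Proposition \ref{extract} now yields $\rho_\theta$.

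b) This follows from (a) and Theorem \ref{scholze}(a) by induction on the length of the tower.

c) We argue again by induction along the tower. At its bottom the statement is Theorem \ref{scholze}(b), or it is empty because the field has no real place. Let $L=K(g)$ with $g^p=a\in K^\times$, and assume the statement for $K$. By (\ref{artin}), Chebotarev's theorem and the Brauer--Nesbitt theorem, the semisimplification of $\Ind_{G_L}^{G_K}\rho_\theta$ is the representation $\rho_\Theta$ attached to the eigensystem of Theorem \ref{induction}. It is therefore odd.

Let $c\in G_L$ be a complex conjugation and $v$ the corresponding real place of $K$. The fixed points of $c$ on $G_K/G_L$ correspond to the real embeddings of $L$ which extend $v$. As $p$ is odd, $X^p-a$ has only one real root, so the identity coset is the only fixed point. The remaining cosets are interchanged in pairs, and they contribute the eigenvalues $1$ and $-1$ equally often to the induced representation. The difference of the two multiplicities is thus the same for $\rho_\theta(c)$ as for $\rho_\Theta(c)$.
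\end{proof}

\section{Relation to the general conjecture}\label{general}

We have used trivial coefficients throughout. This is no loss of generality, and in particular Theorem \ref{main} applies to the reductions of automorphic representations.

\begin{prop}\label{automorphic}
Let $L$ be a $p$-radical extension of a totally real or CM field, let $\pi$ be a regular algebraic cuspidal automorphic representation of $GL_n$ over $L$, and fix an isomorphism $\C\cong\overline{\Q}_p$. Then there is a semisimple representation $\rho:G_L\to GL_n(k)$ such that, for almost all $w$, the Hecke polynomial of $\pi$ at $w$ is $p$-integral and reduces to $\det(1-X\rho(\Frob_w))$.
\end{prop}

\begin{proof}
The assertion is unchanged if we twist $\pi$ by a character of finite order. After such a twist, the Hecke eigenvalues of $\pi$ occur in the cohomology of a locally symmetric manifold of some small $S$-level $U$, with coefficients in an algebraic representation (\cite{C}, section 3.5). We may take $S$ admissible and $U\subset GL_n(\widehat{\cO}_L)$.

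Choose a $U$-stable lattice $\Lambda$ in this representation, over the ring of integers of a sufficiently large finite extension of $\Q_p$ with uniformizer $\varpi$. The cohomology with coefficients in $\Lambda$ is finitely generated, so the eigenvalues are integral. By Nakayama's lemma their reduction $\theta$ occurs in this cohomology modulo $\varpi$, and this embeds into the cohomology with coefficients in $\Lambda/\varpi$.

For sufficiently divisible $M$ the group $U(M)$ acts trivially on $\Lambda/\varpi$. The spectral sequence (\ref{HS}) with coefficients in $\Lambda/\varpi$ then shows that $\theta$ occurs in $H^*(U(M))$. Now apply Theorem \ref{main}.
\end{proof}

It is worth noting why one cannot simply use automorphic induction in characteristic zero. If $\pi$ contributes to cohomology with trivial coefficients, then all embeddings of $L$ above a given embedding of $K$ carry the same infinitesimal character. The induced representation is then not regular, and it is not seen by the cohomology of $GL_{dn}$ over $K$. Theorem \ref{induction} shows that its eigenvalues nevertheless appear there modulo $p$.

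The method has three limitations. First, the congruence (\ref{moebius}) holds in general only modulo $p$. We therefore obtain no representations with coefficients in $\Z/p^2$, and no $p$-adic lift of the representation in Proposition \ref{automorphic}. Second, we have no control over the degree in which $\Theta$ occurs, nor over $\rho_\theta$ at the places above $S$. Third, an inner automorphism of order $p$ of a general linear group over $K$ is conjugation by an element whose $p$-th power is a scalar $a$. Its fixed group is a product of general linear groups over the factors of $K[X]/(X^p-a)$, so inner automorphisms reach no fields beyond the $p$-radical extensions. For instance, our argument says nothing about $A(2,F,p)$ for the cubic field $F$ of discriminant $-23$.

\end{document}
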